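\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb,bbm}
\def\bbr{\mathbb R}
\def\bbs{\mathbb S}
\def\bbt{\mathbb T}
\def\bbone{{\mathbbm 1}}
\def\eps{\varepsilon}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]
\newtheorem{defi}{Definition}[section]
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\begin{document}
\title{Sobolev Inequalities for Stable Forms with Measurable Spectral Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We prove that the energy of a non-degenerate stable L\'evy measure still controls the Gagliardo seminorm when the spectral measure depends measurably on the point. For $d\le 3$, nothing else is assumed on the spectral measure. The proof uses the Kakeya estimate of Wang and Zahl, and the same statement in $\bbr^d$ implies that Nikodym sets in $\bbr^d$ have full dimension. In every dimension, the estimate holds under the usual upper bound for symmetric jump kernels, and it yields ultracontractivity and H\"older regularity. For kernels which are elliptic but not stable, coercivity and H\"older regularity can both fail.
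\end{abstract}

\tableofcontents

\section{Introduction}
\subsection{Overview and main results}
The classical Sobolev and isoperimetric inequalities survive when $\nabla f$ is replaced by $A(x)\nabla f$, with $A$ a measurable and uniformly elliptic matrix field. The reason is a pointwise inequality, and this is the first step in the theory of De Giorgi, Nash and Moser. For jump processes, the role of $A$ is played by the spectral measure of a stable law. Let $\alpha\in(0,2)$, let $\sigma$ be a probability measure on $\bbs^{d-1}$ and let $\nu$ be the symmetric $\alpha$-stable L\'evy measure given by
\begin{align}\label{eq:levy}
\int_{\bbr^d} g(u)\,\nu(du)=\int_{\bbs^{d-1}}\int_{\bbr} g(r\theta)\,\frac{dr}{|r|^{1+\alpha}}\,\sigma(d\theta).
\end{align}
It is non-degenerate when $\sigma$ is not carried by a hyperplane. Quantitatively, for $\kappa>0$, let $\mathfrak S_\kappa$ be the set of probability measures $\sigma$ such that
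\begin{align}\label{eq:nondeg}
\inf_{e\in\bbs^{d-1}}\int_{\bbs^{d-1}}\langle e;\theta\rangle^2\,\sigma(d\theta)\ge\kappa .
\end{align}
For $\alpha\in(1,2)$, Arras and Houdr\'e \cite{AH} obtain Sobolev and isoperimetric inequalities for the heat semigroups of all these laws, singular spectral measures included. Their arguments use that the L\'evy measure is the same at every point. We ask here whether non-degeneracy at each point is already enough.

A \textit{$\kappa$-field} is a Borel map $x\mapsto\sigma_x$ from $\bbr^d$ to $\mathfrak S_\kappa$. The corresponding measures \eqref{eq:levy} are denoted by $\nu_x$. For $s\in(0,1)$, $p\in[1,+\infty)$, an open set $\Omega$ and a Borel function $f$, set
\begin{align}
\mathcal E^\sigma_{s,p}(f;\Omega)&=\int_\Omega\int_{\bbs^{d-1}}\int_{\{r:\,x+r\theta\in\Omega\}}|f(x+r\theta)-f(x)|^p\,\frac{dr}{|r|^{1+sp}}\,\sigma_x(d\theta)\,dx,\label{eq:energy}\\
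[f]^p_{s,p,\Omega}&=\int_\Omega\int_\Omega\frac{|f(x)-f(y)|^p}{\|x-y\|^{d+sp}}\,dx\,dy .\nonumber
\end{align}
For $p=2$, $\alpha=2s$ and $\Omega=\bbr^d$, \eqref{eq:energy} is the squared $L^2$-norm of the gradient-length $\nabla_{\nu_x}f$ of \cite{AH}, now with a variable L\'evy measure. A typical example is $\sigma_x=d^{-1}\sum_i\delta_{v_i(x)}$, where $(v_i(x))_{i\le d}$ is an orthonormal basis depending measurably on $x$. The point $x$ then only sees the values of $f$ on $d$ lines, and no pointwise comparison with $[f]_{s,p,\Omega}$ is available. Our first main result is that the integrated comparison holds nevertheless.

\begin{thm}\label{thm:three}
Let $d\le3$, let $\kappa>0$, let $p\in[1,+\infty)$ and let $s_0\in(0,1)$. Let $\sigma$ be a $\kappa$-field and let $\Omega$ be an open ball or $\bbr^d$. Then, for all $s\in[s_0,1)$ and all lower semicontinuous $f\in W^{s,p}(\Omega)$,
\begin{align}\label{ineq:main}
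[f]^p_{s,p,\Omega}\le C\,\mathcal E^\sigma_{s,p}(f;\Omega),
\end{align}
where $C$ depends only on $\kappa$, $p$ and $s_0$.
\end{thm}
\noindent
Together with the fractional Sobolev embedding \cite[Theorem 6.5]{DPV}, \eqref{ineq:main} gives
\begin{align}\label{ineq:sobiso}
\|f\|^p_{L^{dp/(d-sp)}(\bbr^d)}\le C\,\mathcal E^\sigma_{s,p}(f;\bbr^d),\qquad |F|^{\frac{d-s}{d}}\le C\,\mathcal E^\sigma_{s,1}(\bbone_F;\bbr^d),
\end{align}
for all $f\in\mathcal C^\infty_c(\bbr^d)$ when $sp<d$, and for all bounded open sets $F$ of finite perimeter. Theorem \ref{thm:three} is proved in Sections \ref{sec:reduction} and \ref{sec:three}. The proof combines the solution of the Kakeya set conjecture in $\bbr^3$ by Wang and Zahl \cite{WZ} with Guth's endpoint multilinear Kakeya inequality \cite{Guth}.

An input of this kind cannot be avoided. Call a Borel set $N\subset\bbr^d$ a \textit{Nikodym set} if almost every point of $\bbr^d$ lies on a line which is contained in $N$ up to a set of length zero. There are Nikodym sets of measure zero \cite{Falconer}. They are conjectured to have Hausdorff dimension $d$. This is a companion of the Kakeya conjecture (see \cite[Chapter 11]{Mattila}) and, as far as we know, it is open in high dimensions.

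\begin{thm}\label{thm:nikodym}
Let $d\ge2$ and let $s\in(0,1)$. Assume that the second inequality in \eqref{ineq:sobiso} holds, with one constant $C$, for all $1/(2d)$-fields and all bounded open sets of finite perimeter. Then, every Nikodym set in $\bbr^d$ has Hausdorff dimension at least $d-s$.
\end{thm}
\noindent
The proof is given in Section \ref{sec:nikodym}. We do not know whether Theorem \ref{thm:three} holds for $d\ge4$. By Theorem \ref{thm:nikodym}, a positive answer would settle the above conjecture.

The obstruction is that the jumps from a large set might all land in a small one. In the theory of Dirichlet forms, this is ruled out by symmetry and by the upper bound on the kernel. We say that $\sigma$ has \textit{bounded inflow}, with constant $\Lambda$, if, for all $L>0$ and all Borel sets $G$,
\begin{align}\label{eq:inflow}
\int_{\bbr^d}\int_{\bbs^{d-1}}\frac1{2L}\int_{-L}^L\bbone_G(x+r\theta)\,dr\,\sigma_x(d\theta)\,dx\le\Lambda|G| .
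\end{align}
This requires no continuity in $x$. For instance, it holds if $\sigma_x\le\Lambda\sigma_0$ for one probability measure $\sigma_0$, however singular.

\begin{thm}\label{thm:all}
Let $d\ge1$, let $p\in[1,+\infty)$ and let $s_0\in(0,1)$. Let $\sigma$ be a $\kappa$-field satisfying \eqref{eq:inflow} and let $\Omega$ be an open ball or $\bbr^d$. Then, \eqref{ineq:main} holds for all $s\in[s_0,1)$ and all $f\in W^{s,p}(\Omega)$, with $C$ depending only on $d$, $\kappa$, $\Lambda$, $p$ and $s_0$.
\end{thm}
\noindent
Theorem \ref{thm:all} is proved in Sections \ref{sec:reduction} and \ref{sec:entropy}. Kakeya estimates are replaced there by an entropy argument, which exploits that a stable measure uses the same directions at all scales. As a consequence, the De Giorgi--Nash--Moser theory extends to singular jump kernels whose directions vary measurably.

\begin{cor}\label{cor:DGNM}
Let $d\ge1$ and let $0<\alpha_0\le\alpha<2$. Let $J(x,dy)$ be a kernel such that $J(x,dy)\,dx$ is symmetric. Assume that, for some $\kappa$-field $\sigma$, all $x\in\bbr^d$ and all $r>0$,
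\begin{align}\label{eq:J}
J(x,x+du)\ge(2-\alpha)\,\nu_x(du),\qquad J\big(x,B(x,2r)\setminus B(x,r)\big)\le(2-\alpha)\Lambda r^{-\alpha}.
\end{align}
Then, with constants depending only on $d$, $\alpha_0$, $\kappa$ and $\Lambda$:
\begin{enumerate}
\item for $\Omega$ an open ball or $\bbr^d$ and all $f\in H^{\alpha/2}(\Omega)$,
\begin{align}\label{eq:comparable}
\int_\Omega\int_\Omega|f(x)-f(y)|^2J(x,dy)\,dx\asymp(2-\alpha)\,[f]^2_{\alpha/2,2,\Omega};
\end{align}
\item the semigroup of this Dirichlet form on $H^{\alpha/2}(\bbr^d)$ satisfies $\|P_t\|_{L^1\to L^\infty}\le Ct^{-d/\alpha}$, for all $t>0$;
\item there is $\gamma>0$ such that $\|f\|_{\mathcal C^\gamma(B(0,1/2))}\le C\|f\|_{L^\infty(\bbr^d)}$, for all bounded $f\in H^{\alpha/2}_{\operatorname{loc}}(\bbr^d)$ with
\begin{align}\label{eq:weak}
\int_{\bbr^d}\int_{\bbr^d}(f(x)-f(y))(\varphi(x)-\varphi(y))\,J(x,dy)\,dx=0,\qquad\varphi\in\mathcal C^\infty_c(B(0,1)).
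\end{align}
\end{enumerate}
\end{cor}

\subsection{Literature review on coercivity estimates}
When $\sigma_x$ does not depend on $x$, the case $p=2$, $\Omega=\bbr^d$ of \eqref{ineq:main} is Plancherel's theorem. Dyda and Kassmann \cite{DK} prove the version on balls for kernels comparable to a fixed stable measure. They also show that \eqref{eq:comparable}, with an upper bound on the kernel, implies H\"older estimates. For kernels whose support moves with the point, Bux, Kassmann and Schulze \cite{BKS} allow an arbitrary double cone of fixed aperture at each point. Chaker and Silvestre \cite{CS} only ask for a pointwise lower bound on a set of positive density. These two results need an absolutely continuous part. On the other hand, \cite{CS} does not assume homogeneity, so it is not contained in ours.

Whether a lower bound on the second moments of the kernel, at every point and scale, implies coercivity is a question discussed in \cite{IS,CS}. Fern\'andez-Real and Ros-Oton \cite{FR} list the H\"older estimate for singular kernels in divergence form as an open problem, and prove it under a small oscillation hypothesis. The closest work is the recent preprint of Bux and Hepp \cite{BH}, which establishes comparability for a class of space-dependent singular measures. Theorem \ref{thm:nikodym} shows that a result of this type, valid in all dimensions and for all orders, must either restrict the dependence on the point or prove the Nikodym conjecture.

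Some of our tools are borrowed. The greedy choice of convex sets in Lemma \ref{lem:cover} is the factoring procedure of \cite{WZ}. Section \ref{sec:entropy} is inspired by the local entropy averages of Hochman and Shmerkin \cite{HS} and by the blow-up argument of De Philippis and Rindler \cite{DR}. The martingale in the Appendix is modeled on a construction of Kahane \cite{Kahane}. Doubling weights which vanish on a set of positive measure go back to Fefferman and Muckenhoupt \cite{FM}.

\subsection{Side results}
Stability cannot be replaced by ellipticity at each scale separately. For orders below one, the next result answers negatively the question on second moments recalled above.

\begin{prop}\label{prop:counter}
Let $d\ge1$ and let $\alpha\in(0,1)$. There is a symmetric kernel $J(x,dy)=k(x,y)\,dy$ such that
\begin{align}\label{eq:balls}
C^{-1}r^{-\alpha}\le J(x,B(z,r))\le Cr^{-\alpha}\qquad\text{whenever }\|z-x\|=2r,
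\end{align}
and for which the lower bound in \eqref{eq:comparable} fails, even for $\Omega=\bbr^d$ and $f\in\mathcal C_c^\infty(\bbr^d)$. Moreover, \eqref{eq:weak} has a bounded solution in $H^{\alpha/2}_{\operatorname{loc}}(\bbr^d)$ with no continuous version.
\end{prop}
\noindent
Note that \eqref{eq:balls} implies an upper bound as in \eqref{eq:J}. It also implies that $\int_{B(x,r)}\langle y-x;e\rangle_+^2\,J(x,dy)\ge cr^{2-\alpha}$, for all $x$, all $r>0$ and all unit vectors $e$.

\subsection{Organization}
Section \ref{sec:prelim} collects the quoted theorems and two elementary lemmas. Section \ref{sec:reduction} reduces Theorems \ref{thm:three} and \ref{thm:all} to a single statement about sets. That statement is proved in Section \ref{sec:three} for $d\le3$, and in Section \ref{sec:entropy} under \eqref{eq:inflow}. Section \ref{sec:nikodym} deals with Nikodym sets, and the Appendix contains the proof of Proposition \ref{prop:counter}.

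\section{Notations and preliminaries}\label{sec:prelim}
Balls are open, and $B_r=B(0,r)$. We write $|E|$ for the Lebesgue outer measure and $\mathcal H^1$ for length. Cubes are half-open. For $\beta\in(0,1)$, let $P_\beta(F;\Omega)=[\bbone_F]_{\beta,1,\Omega}$. If $Q$ is a cube of side $\ell$, then
\begin{align}\label{ineq:cube}
\min(|F\cap Q|,|Q\setminus F|)\le\frac{2\,|F\cap Q|\,|Q\setminus F|}{|Q|}\le C\ell^\beta P_\beta(F;Q).
\end{align}
The space $W^{\beta,1}(B_1)$ embeds continuously in $L^{d/(d-\beta)}(B_1)$ and compactly in $L^1(B_1)$ (see \cite[Theorems 6.7 and 7.1]{DPV}). With the analogue of \eqref{ineq:cube} for balls, this gives
\begin{align}\label{ineq:reliso}
\min(|F\cap B_1|,|B_1\setminus F|)^{1-\frac\beta d}\le CP_\beta(F;B_1).
\end{align}

A \textit{$\delta$-tube} is the $\delta$-neighborhood of a unit segment. Two $\delta$-tubes are \textit{essentially distinct} if $|T\cap T'|\le|T|/2$. For a finite family $\bbt$ of tubes, let
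\begin{align*}
\Delta(\bbt)=\max_{W\text{ convex}}\frac1{|W|}\sum_{T\in\bbt,\ T\subset W}|T| .
\end{align*}
The following is \cite[Corollary 1.10]{WZ}.

\begin{thm}[Wang and Zahl]\label{thm:WZ}
For all $\eps>0$, there are $K,\delta_0>0$ with the following property. Let $\delta\le\delta_0$, let $\bbt$ be a family of essentially distinct $\delta$-tubes in the unit ball of $\bbr^3$, and let $Y(T)\subset T$ be measurable with $|Y(T)|\ge\lambda|T|$. Then,
\begin{align*}
\Big|\bigcup_{T\in\bbt}Y(T)\Big|\ge\delta^\eps\lambda^K\Delta(\bbt)^{-1}\sum_{T\in\bbt}|T| .
\end{align*}
\end{thm}
\noindent
A \textit{cylinder} is the $r$-neighborhood of a line of $\bbr^3$, and its \textit{cross-section} is $\pi r^2$.

\begin{thm}[Guth]\label{thm:Guth}
For $i=1,2,3$, let $E_i$ be a countable union of cylinders of total cross-section $a_i$. Assume that $|\det(\theta_1,\theta_2,\theta_3)|\ge b$ whenever $\theta_i$ is the direction of a cylinder of the $i$-th family. Then, $|E_1\cap E_2\cap E_3|\le Cb^{-1/2}(a_1a_2a_3)^{1/2}$.
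\end{thm}
\noindent
For finitely many cylinders of the same radius, this follows from \cite[Theorem 1]{Guth}. In general, pass to finite subfamilies and cover each cylinder by parallel ones of the smallest radius present.

\begin{lem}\label{lem:directions}
There is $c_0=c_0(\kappa)\in(0,1)$, with $(1+c_0)^{n_0}=4$ for an integer $n_0$, such that the following holds for all $\sigma\in\mathfrak S_\kappa$.
\begin{enumerate}
\item For all $e\in\bbs^{d-1}$, $\sigma(\{\theta:\langle e;\theta\rangle^2\ge\kappa/2\})\ge\kappa/2$ and $\sigma(e^\perp)\le1-\kappa$.
\item If $x\in B(z,(1+c_0)r)$, then $\sigma(\{\theta:\mathcal H^1((x+\bbr\theta)\cap B(z,r))\ge c_0r\})\ge\kappa/2$.
\end{enumerate}
\end{lem}

\begin{proof}
The first point is immediate from \eqref{eq:nondeg}. For the second, take $e$ parallel to $x-z$. If $\langle e;\theta\rangle^2\ge\kappa/2$, the distance from $z$ to $x+\bbr\theta$ is at most $(1+c_0)r\sqrt{1-\kappa/2}$. For $c_0$ small, this is at most $r\sqrt{1-\kappa/4}$, so the chord has length at least $\sqrt\kappa\,r\ge c_0r$.
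\end{proof}
\noindent
From now on, $R=5d$. Let $\omega(z,\rho)$ be the mean value of $|f-f_{B(z,\rho)}|$ over $B(z,\rho)$, where $f_{B(z,\rho)}$ is the mean value of $f$ on that ball.

\begin{lem}\label{lem:osc}
Let $f\in L^p(B_1)$ and let $W(t)=\|\omega(\cdot,t/R)\|_{L^p(B_{1-t})}$. Then, for all $s\in[s_0,1)$,
\begin{align*}
[f]^p_{s,p,B_1}\le C(d,p,s_0)\int_0^{1/2}W(t)^p\,\frac{dt}{t^{1+sp}} .
\end{align*}
\end{lem}

\begin{proof}
Fix $\chi\in\mathcal C_c^\infty(B_1)$ with integral one. For $x\in B_1$ and $t\in(0,1/2]$, set
\begin{align*}
f_t(x)=\int_{B_1} f\Big((1-t)x+\frac tRw\Big)\chi(w)\,dw .
\end{align*}
The derivatives $\partial_tf_t(x)$ and $\nabla f_t(x)$ are integrals of $f$ against kernels of mean zero. These kernels are supported in $B((1-t)x,t/R)$ and bounded by $Ct^{-d-1}$. Hence, both derivatives have $L^p(B_1)$-norm at most $CW(t)/t$. Moreover, $f_t\to f$ in $L^p(B_1)$ as $t\to0$. For $\|h\|<2$ and $t=\|h\|/4$, the convexity of $B_1$ gives
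\begin{align*}
\|f(\cdot+h)-f\|_{L^p(B_1\cap(B_1-h))}&\le2\|f-f_t\|_{L^p(B_1)}+\|h\|\,\|\nabla f_t\|_{L^p(B_1)}\\
&\le C\int_0^tW(\tau)\frac{d\tau}\tau+CW(t).
\end{align*}
Take the $p$-th power, integrate against $\|h\|^{-d-sp}dh$ and apply Hardy's inequality, whose constant is $s^{-p}\le s_0^{-p}$.
\end{proof}

\section{From sets to functions}\label{sec:reduction}
The \textit{outflow} of a Borel set $F$ is
\begin{align*}
\mathcal O^\sigma(F)=\int_{F\cap B_R}\int_{\bbs^{d-1}}\mathcal H^1\big((x+\bbr\theta)\cap(B_R\setminus F)\big)\,\sigma_x(d\theta)\,dx .
\end{align*}
The core of the paper is that a non-trivial set with some regularity cannot have a small outflow.

\begin{prop}\label{prop:key}
Let $\beta\in(0,1)$, let $M\ge1$, let $\sigma$ be a $\kappa$-field and let $F$ be a Borel set with
\begin{align}\label{eq:nontrivial}
P_\beta(F;B_R)\le M,\qquad\min(|F\cap B_1|,|B_1\setminus F|)\ge1/M .
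\end{align}
Assume that either \textup{(a)} $d\le3$ and $F$ is open, or \textup{(b)} $\sigma$ satisfies \eqref{eq:inflow}. Then, $\mathcal O^\sigma(F)\ge\eta$, where $\eta>0$ depends only on $d$, $\kappa$, $\beta$, $M$ and, in case \textup{(b)}, on $\Lambda$.
\end{prop}
\noindent
Let us first deduce the two coercivity theorems from it.\\

\noindent
\textit{Proof of Theorems \ref{thm:three} and \ref{thm:all}.}
The hypotheses are invariant under translations and dilations, and $\bbr^d$ is an increasing union of balls. So it is enough to treat $\Omega=B_1$. Set $\beta=s_0/3$ and $\gamma=2s_0/3$.\\
\textbf{Step 1:} For all $\eps>0$, there is $C_\eps$ such that, for all $F$ as in (a) or (b),
\begin{align}\label{ineq:sets}
m(F):=\min(|F\cap B_1|,|B_1\setminus F|)\le\eps P_\beta(F;B_R)+C_\eps\,\mathcal O^\sigma(F).
\end{align}
Indeed, if $m(F)<1/M$, then \eqref{ineq:reliso} gives $m(F)\le CM^{-\beta/d}P_\beta(F;B_R)$. If $P_\beta(F;B_R)>M$, then $m(F)\le|B_1|M^{-1}P_\beta(F;B_R)$. In the remaining case, Proposition \ref{prop:key} gives $m(F)\le|B_1|\eta^{-1}\mathcal O^\sigma(F)$. It suffices to take $M$ large.\\
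\textbf{Step 2:} Let $f$ be defined on $B_R$. Apply \eqref{ineq:sets} to the sets $\{f>a\}$, which are open if $f$ is lower semicontinuous, and integrate over $a\in\bbr$. The integral of $m(\{f>a\})$ is the $L^1(B_1)$-distance from $f$ to a median. Thus, after renaming $\eps$,
\begin{align*}
\omega(0,1)\le\eps[f]_{\beta,1,B_R}+C_\eps\int_{B_R}\int_{\bbs^{d-1}}\int_{\{x+r\theta\in B_R\}}|f(x+r\theta)-f(x)|\,dr\,\sigma_x(d\theta)\,dx .
\end{align*}
Since $\beta<\gamma$, H\"older's inequality gives $[f]_{\beta,1,B_R}\le C[f]_{\gamma,p,B_R}$. Use H\"older's inequality in the last term as well, and rescale. For all $\eps>0$ and every ball $B=B(z,t)$ on which $f$ is defined,
\begin{align*}
\omega(z,t/R)^p\le\eps\,t^{\gamma p-d}[f]^p_{\gamma,p,B}+\frac{C_\eps}{t^{d+1}}\int_B\int_{\bbs^{d-1}}\int_{\{x+r\theta\in B\}}|f(x+r\theta)-f(x)|^p\,dr\,\sigma_x(d\theta)\,dx .
\end{align*}
\textbf{Step 3:} Let $f\in W^{s,p}(B_1)$ and integrate the last inequality over $z\in B_{1-t}$. This gives
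\begin{align*}
W(t)^p&\le C\eps\,t^{\gamma p}\int_{B_1}\int_{B_1\cap B(x,2t)}\frac{|f(x)-f(y)|^p}{\|x-y\|^{d+\gamma p}}\,dy\,dx\\
&\quad+\frac{C_\eps}{t}\int_{B_1}\int_{\bbs^{d-1}}\int_{\{|r|<2t,\ x+r\theta\in B_1\}}|f(x+r\theta)-f(x)|^p\,dr\,\sigma_x(d\theta)\,dx .
\end{align*}
Integrate against $t^{-1-sp}dt$, and recall that $s-\gamma\ge s_0/3$. By Lemma \ref{lem:osc},
\begin{align*}
[f]^p_{s,p,B_1}\le C\eps\,[f]^p_{s,p,B_1}+C_\eps\,\mathcal E^\sigma_{s,p}(f;B_1),
\end{align*}
with $C=C(d,p,s_0)$. Since $[f]_{s,p,B_1}$ is finite, the choice $\eps=1/(2C)$ proves \eqref{ineq:main}.\qed

\section{Arbitrary fields in dimension at most three}\label{sec:three}
In this section, we prove case (a) of Proposition \ref{prop:key}. The first two lemmas take place in $\bbr^3$. They show that the lines which spend a definite length in a small set can be covered by few cylinders.

\begin{lem}\label{lem:cover}
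For all $\eps>0$, there are $C,K>0$ with the following property. Let $\delta,\lambda\in(0,1]$, let $Z$ be a union of dyadic cubes of side $\delta$ and let $U\subset\bbs^2$. Let $X$ be the set of points of $B_{1/4}$ lying on a line $L$ with direction in $U$ and with $\mathcal H^1(L\cap Z\cap B_{1/4})\ge\lambda$. Then, $X$ is covered by cylinders with directions in $U$ and total cross-section at most $C\delta^{-\eps}\lambda^{-K}|Z|$.
\end{lem}

\begin{proof}
We may assume that $X$ is not empty. If $\delta$ is bounded from below, then so is $|Z|$, and one cylinder suffices. So let $\delta$ be small. To each line $L$ as above, attach the $\delta$-tube with axis $L$ centered at the point of $L$ closest to the origin. This tube $T$ lies in $B_1$ and contains $L\cap B_{1/4}$. If $Z'$ is the $\delta$-neighborhood of $Z$, then $|T\cap Z'|\ge c\lambda|T|$ and $|Z'|\le27|Z|$. Let $\bbt_1$ be a maximal essentially distinct family of such tubes. It has at most $\delta^{-C}$ elements, and every point of $X$ is within $C\delta$ of one of them.

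As long as $\bbt_k$ is not empty, choose a convex set $W_k$ attaining $\Delta_k:=\Delta(\bbt_k)$. Let $\bbt_{k+1}$ be obtained by removing from $\bbt_k$ the tubes contained in $W_k$. The sequence $(\Delta_k)$ is non-increasing, with values in $[1,\delta^{-C}]$. For $i\ge0$, let $I_i$ be the set of indices $k$ with $2^i\le\Delta_k<2^{i+1}$, and let $\bbt^{(i)}$ be the family of tubes removed at these steps. Then $\bbt^{(i)}\subset\bbt_{\min I_i}$, so that $\Delta(\bbt^{(i)})<2^{i+1}$. By Theorem \ref{thm:WZ} with $Y(T)=T\cap Z'$,
\begin{align*}
\sum_{k\in I_i}|W_k|\le2^{-i}\sum_{T\in\bbt^{(i)}}|T|\le C\delta^{-\eps/2}\lambda^{-K}|Z| .
\end{align*}
There are $O(\log(1/\delta))$ values of $i$. Hence, $\sum_k|W_k|\le C\delta^{-\eps}\lambda^{-K}|Z|$.

Each $W_k$ contains a tube, whose direction $\theta$ belongs to $U$. By convexity, the projection of $W_k$ on $\theta^\perp$ has area at most $3|W_k|$. This projection is convex and contains a disc of radius $\delta$. Therefore, the $C\delta$-neighborhood of $W_k$ is covered by at most $C'|W_k|\delta^{-2}$ cylinders of radius $\delta$ and direction $\theta$. These neighborhoods cover $X$.
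\end{proof}

\begin{lem}\label{lem:heavy}
Let $\beta,\eps,\lambda,b\in(0,1)$ and let $A\ge1$. Let $G\subset B_{1/4}$ be open with $P_\beta(G;\bbr^3)\le A$. Call a line $L$ heavy if $\mathcal H^1(L\cap G)\ge\lambda$. Let $X_1$ be the set of points of $B_{1/4}$ lying on a heavy line. Let $X_3$ be the set of points of $B_{1/4}$ lying on three heavy lines whose directions satisfy $|\det(\theta_1,\theta_2,\theta_3)|\ge b$. Then,
\begin{align*}
|X_1|\le CA^\eps|G|^{1-\eps},\qquad|X_3|\le C\big(A^\eps|G|^{1-\eps}\big)^{3/2},
\end{align*}
where $C$ depends only on $\beta$, $\eps$, $\lambda$ and $b$.
\end{lem}

\begin{proof}
For $j\ge0$, let $G_j$ be the union of the dyadic cubes $Q$ of side $2^{-j}$ with $|G\cap Q|\ge|Q|/2$. Then $|G_j|\le2|G|$, and $|G_j\triangle G|\le CA2^{-j\beta}$ by \eqref{ineq:cube}. Set $Z_0=G_0$ and $Z_j=G_j\setminus G_{j-1}$. Each $Z_j$ is a union of dyadic cubes of side $2^{-j}$, and
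\begin{align*}
|Z_j|\le\min\big(2|G|,CA2^{-j\beta}\big)\le CA^\eps|G|^{1-\eps}2^{-j\beta\eps}.
\end{align*}
Since $G$ is open, \textit{every} point of $G$ lies in $G_j$ for $j$ large, so $G\subset\bigcup_jZ_j$. A heavy line therefore meets some $Z_j\cap B_{1/4}$ in length at least $\lambda/(2(j+1)^2)$. Let $U\subset\bbs^2$. Apply Lemma \ref{lem:cover} to each $Z_j$, with $\beta\eps/2$ in place of $\eps$. The points of $B_{1/4}$ on heavy lines with direction in $U$ are then covered by cylinders with directions in $U$ and total cross-section at most
\begin{align*}
C\sum_{j\ge0}2^{j\beta\eps/2}(j+1)^{2K}|Z_j|\le CA^\eps|G|^{1-\eps}.
\end{align*}
The choice $U=\bbs^2$ gives the bound on $|X_1|$. For $X_3$, cover $\bbs^2$ by finitely many caps, so small that the determinant varies by at most $b/2$ on each product of three caps. Then apply Theorem \ref{thm:Guth} to each triple of caps containing three directions with determinant at least $b$ in absolute value.
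\end{proof}
\noindent
The first estimate of Lemma \ref{lem:heavy} propagates smallness to a slightly larger ball, at a small cost. The second one improves smallness in a smaller ball. We now alternate the two.\\

\noindent
\textit{Proof of Proposition \ref{prop:key}, case} (a).
We prove the statement for $d=3$ with $R$ replaced by $5$, which is stronger. The cases $d<3$ follow by considering $F\times\bbr^{3-d}$ and the field $\frac12\sigma_x+\frac1{2(3-d)}\sum_{i>d}\delta_{e_i}$, since the added directions produce no outflow.

Assume that $\mathcal O^\sigma(F)\le\eta$. We choose $\eps$ first, then a small dyadic radius $r_0$, and then $\eta$. The constants $C$ do not depend on $r_0$ or $\eta$.\\
\textbf{Step 1:} For $x\in B_5$, let $\Theta_x$ be the set of directions $\theta$ such that $x+\bbr\theta$ meets $B_5\setminus F$ in length at most $\eta^{1/4}$. By Markov's inequality, $\sigma_x(\Theta_x)\ge1-\eta^{1/4}$ for all $x\in F\cap B_5$ outside a set of measure $\eta^{1/2}$. Call these points good, and assume that $\eta^{1/4}<\min(\kappa,c_0r_0)/2$. At a good point, $\Theta_x$ meets every set of $\sigma_x$-measure at least $\kappa/2$. In particular, it meets the sets of Lemma \ref{lem:directions}. Choosing $e$ successively orthogonal to the directions already selected, we find $\theta_1,\theta_2,\theta_3\in\Theta_x$ with $|\det(\theta_1,\theta_2,\theta_3)|\ge\kappa/2$.\\
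\textbf{Step 2:} By \eqref{eq:nontrivial}, $\int_{B_1\setminus F}|F\cap B(z,r_0)|\,dz\le Mr_0^{3+\beta}$. So there is $z\in B_1$ such that $\phi(r):=r^{-3}|F\cap B(z,r)|$ satisfies $\phi(r_0)\le M^2r_0^\beta$. Set $\tau=r_0^{\beta/2}$. For $r_0$ small, $\phi(r_0)\le\tau$.

For $r\in[r_0,4]$, let $G$ be the image of $F\cap B(z,r)$ under $x\mapsto(x-z)/(8r)$. It is open, and $P_\beta(G;\bbr^3)\le A:=Cr_0^{-3}$. Use Lemma \ref{lem:heavy} with $\lambda=c_0/16$ and $b=\kappa/2$. By Step 1, the good points of $B(z,(1+c_0)r)$ are mapped into $X_1$, and those of $B(z,r/2)$ are mapped into $X_3$. Therefore, as long as all radii are at most $4$,
\begin{align}
\phi((1+c_0)r)&\le CA^\eps\phi(r)^{1-\eps}+\eta^{1/2}r_0^{-3},\label{ineq:spread}\\
\phi(r/2)&\le C\big(A^\eps\phi(r)^{1-\eps}\big)^{3/2}+8\eta^{1/2}r_0^{-3}.\label{ineq:improve}
\end{align}
\textbf{Step 3:} Fix $\eps$ so that $\gamma:=8\eps/\beta$ satisfies $(n_0+1)\gamma=1/4$. If $\phi(r)\le\tau^a$ with $0<a\le1$, then $A^\eps\phi(r)^{1-\eps}\le C\tau^{a-7\eps/\beta}$. Hence, for $r_0$ small and $8\eta^{1/2}r_0^{-3}\le\tau^2/2$, \eqref{ineq:spread} and \eqref{ineq:improve} give
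\begin{align*}
\phi(r)\le\tau^a\quad\Longrightarrow\quad\phi((1+c_0)r)\le\tau^{a-\gamma}\quad\text{and}\quad\phi(r/2)\le\tau^{\frac32(a-\gamma)}.
\end{align*}
Suppose that $\phi(r)\le\tau$ for some $r\in[r_0,1]$. Applying the first conclusion $n_0$ times gives $\phi(4r)\le\tau^{1-n_0\gamma}$. The second one then gives $\phi(2r)\le\tau^{9/8}\le\tau$. By induction from $r_0$, we get $\phi(2)\le\tau$, and so $|F\cap B_1|\le8\tau$. For $r_0$ small, this contradicts \eqref{eq:nontrivial}.\qed

\section{Bounded inflow in every dimension}\label{sec:entropy}
In this section, constants depend only on $d$, $\kappa$ and $\Lambda$, unless stated otherwise. If $F$ has no outflow, then the Lebesgue measure restricted to $F$ inherits \eqref{eq:inflow}. This leads to the following class of measures.

\begin{defi}
Let $U$ be open, let $\mu$ be a finite measure on $U$ and let $\sigma$ be a $\kappa$-field. The pair $(\mu,\sigma)$ is admissible in $U$ if, for all $L>0$ and all non-negative $\varphi\in\mathcal C_c(U)$,
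\begin{align}\label{eq:admissible}
\int_U\int_{\bbs^{d-1}}\frac1{2L}\int_{-L}^L\varphi(x+r\theta)\,dr\,\sigma_x(d\theta)\,\mu(dx)\le\Lambda\int_U\varphi\,d\mu .
\end{align}
\end{defi}
\noindent
Inequality \eqref{eq:admissible} compares two measures on $U$, so it extends to non-negative Borel functions vanishing outside $U$. Admissibility is preserved by translations, dilations, multiplication of $\mu$ by a constant and restriction to an open subset.

It is also preserved by limits. If the measures $\sigma^k_x(d\theta)\mu_k(dx)$ have bounded masses, a subsequence converges vaguely on $U\times\bbs^{d-1}$ to a measure $\sigma_x(d\theta)\mu(dx)$. The linear inequalities \eqref{eq:nondeg} pass to the limit, so $\sigma$ may be taken to be a $\kappa$-field. Along this subsequence, the left-hand side of \eqref{eq:admissible} is lower semicontinuous and the right-hand side converges.

\begin{lem}\label{lem:ac}
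Let $(\mu,\sigma)$ be admissible in $U$. Then,
\begin{enumerate}
\item $\mu(B(z,r))\le C\mu(B(z,r/2))$ whenever $B(z,r)\subset U$, and $\mu$ vanishes on hyperplanes;
\item if $\sigma_x$ is constant $\mu$-almost everywhere in an open set $V\subset U$, then $\mu$ is absolutely continuous in $V$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $B(z,(1+c_0)r)\subset U$, and take $\varphi=\bbone_{B(z,r)}$ and $L=3r$ in \eqref{eq:admissible}. By Lemma \ref{lem:directions}, $(\kappa c_0/12)\,\mu(B(z,(1+c_0)r))\le\Lambda\mu(B(z,r))$. The doubling property follows by iteration. If $x\in U$ lies on a hyperplane $H$, it gives $\mu(B(x,r)\setminus H)\ge c\mu(B(x,r))$ for all small $r$. Thus, $\mu(H)=0$ by the density theorem for Radon measures.

For the second point, let $\sigma_x=\sigma_0$ in $V$ and let $B(z,(d+1)r)\subset V$. Let $\pi$ be the law of $t\theta$, where $t$ is uniform on $[-r,r]$ and $\theta$ is independent with law $\sigma_0$. By \eqref{eq:admissible}, $\mu|_V*\pi\le\Lambda\mu$ in $U$. Applying this $d$ times gives
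\begin{align*}
\mu|_{B(z,r)}*\pi^{*d}\le\Lambda^d\mu|_{B(z,(d+1)r)} .
\end{align*}
By Lemma \ref{lem:directions}, $d$ independent directions with law $\sigma_0$ form a basis with probability at least $\kappa^d$. So $\pi^{*d}$ has an absolutely continuous part of mass at least $\kappa^d$. With the doubling property, the absolutely continuous part $\mu^a$ of $\mu$ satisfies $\mu^a(B)\ge c\mu(B)$ for every ball $B\subset V$. But $\mu^a(B(z,r))/\mu(B(z,r))$ tends to zero at almost every $z$ with respect to the singular part of $\mu$. Hence, the singular part vanishes in $V$.
\end{proof}
\noindent
For a cube $Q$ of side $\ell$, let $Q^*$ be the concentric ball of radius $2\sqrt d\,\ell$. Let $\mathcal D_n(Q)$ be the family of its $2^{dn}$ dyadic subcubes of side $2^{-n}\ell$. If $Q'\in\mathcal D_1(Q)$, then $Q\subset(Q')^*\subset Q^*$. So, for a pair admissible in $Q^*$, Lemma \ref{lem:ac} gives
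\begin{align}\label{ineq:child}
\mu(Q^*)\le C\mu(Q),\qquad\mu(Q)\le C\mu(Q').
\end{align}
When $\mu(Q)>0$, set $\rho_Q=\mu(Q)/|Q|$ and define the entropy
\begin{align*}
H_n(Q)=\sum_{Q'\in\mathcal D_n(Q)}\frac{\mu(Q')}{\mu(Q)}\log\frac{\rho_{Q'}}{\rho_Q}\le dn .
\end{align*}
The next lemma shows that admissible measures cannot concentrate at a polynomial rate. The averages of the field over dyadic cubes form a bounded martingale, so the field looks constant at most scales. At those scales, Lemma \ref{lem:ac} prevents concentration.

\begin{lem}\label{lem:entropy}
For all $\eps>0$, there is $C_\eps$ such that $H_n(Q)\le\eps n+C_\eps$, for all $n\ge0$ and every pair admissible in $Q^*$ with $\mu(Q)>0$.
\end{lem}

\begin{proof}
Let $(g_i)_{i\ge1}$ be dense in the unit ball of $\mathcal C(\bbs^{d-1})$. The map $S(\sigma)=(2^{-i}\int g_i\,d\sigma)_{i\ge1}$ is affine, weakly continuous and injective from the probability measures to the unit ball of $\ell^2$. Set
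\begin{align*}
S_Q=\frac1{\mu(Q)}\int_QS(\sigma_x)\,\mu(dx),\qquad V_n(Q)=\sum_{Q'\in\mathcal D_n(Q)}\frac{\mu(Q')}{\mu(Q)}\|S_{Q'}-S_Q\|_{\ell^2}^2 .
\end{align*}
\textbf{Step 1:} There is an integer $N=N(\eps)$ such that, for each pair as in the statement, some $k\in\{1,\dots,N\}$ satisfies
\begin{align}\label{ineq:window}
H_k(Q)\le\eps k+NV_k(Q).
\end{align}
Otherwise, let $Q=[0,1)^d$ and let $(\mu_N,\sigma^N)$ be admissible pairs with $\mu_N(Q)=1$ which violate \eqref{ineq:window} for all $k\le N$. By \eqref{ineq:child}, a subsequence converges to a pair $(\mu,\sigma)$ admissible in $Q^*$. Since $\mu$ vanishes on hyperplanes, the masses of all dyadic subcubes $Q'$ and the vectors $S_{Q'}$ converge. As $H_k(Q)\le dk$, the limit satisfies $V_k(Q)=0$ and $H_k(Q)\ge\eps k$, for all $k\ge1$.

By the martingale convergence theorem, $S(\sigma_x)$, and hence $\sigma_x$, is constant $\mu$-almost everywhere in $Q$. By Lemma \ref{lem:ac}, $\mu$ is absolutely continuous in $Q$. Let $\rho_k(x)=\rho_{Q'}$ for $x\in Q'\in\mathcal D_k(Q)$. Then $k^{-1}\log\rho_k\le d$, and $k^{-1}\log\rho_k\to0$ $\mu$-almost everywhere. Fatou's lemma gives $\limsup_kH_k(Q)/k\le0$, a contradiction.\\
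\textbf{Step 2:} We show by induction on $n$ that, for all cubes and pairs as in the statement,
\begin{align*}
H_n(Q)\le\eps n+dN+N\big(1-\|S_Q\|^2_{\ell^2}\big).
\end{align*}
This is clear for $n\le N$. For $n>N$, take $k$ as in \eqref{ineq:window}, and write
\begin{align*}
H_n(Q)&=H_k(Q)+\sum_{Q'\in\mathcal D_k(Q)}\frac{\mu(Q')}{\mu(Q)}H_{n-k}(Q'),\\
\sum_{Q'\in\mathcal D_k(Q)}\frac{\mu(Q')}{\mu(Q)}\|S_{Q'}\|^2_{\ell^2}&=\|S_Q\|^2_{\ell^2}+V_k(Q).
\end{align*}
Insert \eqref{ineq:window} and the induction hypothesis in the first identity. By the second one, the terms $NV_k(Q)$ cancel. The lemma follows with $C_\eps=(d+1)N$.
\end{proof}

\noindent
\textit{Proof of Proposition \ref{prop:key}, case} (b).
Assume, by contradiction, that there are $\kappa$-fields $\sigma^k$ satisfying \eqref{eq:inflow} and sets $F_k$ satisfying \eqref{eq:nontrivial}, with $\mathcal O^{\sigma^k}(F_k)\to0$. Along a subsequence, $\bbone_{F_k}\to\bbone_F$ in $L^1(B_R)$, and $F$ satisfies \eqref{eq:nontrivial}. Let $\varphi\in\mathcal C_c(B_R)$ be non-negative, and write $\varphi=\varphi\bbone_{F_k}+\varphi\bbone_{B_R\setminus F_k}$. By \eqref{eq:inflow}, the left-hand side of \eqref{eq:admissible} for the pair $(\bbone_{F_k}dx,\sigma^k)$ in $B_R$ is at most
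\begin{align*}
\Lambda\int_{F_k}\varphi\,dx+\frac{\|\varphi\|_\infty}{2L}\,\mathcal O^{\sigma^k}(F_k).
\end{align*}
Passing to the limit, we find a $\kappa$-field $\sigma$ such that $(\mu,\sigma)$ is admissible in $B_R$, where $\mu=\bbone_Fdx$. In the rest of the proof, constants may also depend on $\beta$ and $M$.

Let $Q_0=[-1,1)^d$, so that $B_1\subset Q_0$ and $Q_0^*\subset B_R$. For a small $\tau>0$, let $\mathcal Q$ be the family of the maximal dyadic subcubes $Q$ of $Q_0$ with $\rho_Q\le\tau$. They cover almost all of $Q_0\setminus F$. By \eqref{ineq:child} and maximality, each of them satisfies $\rho_Q\ge c\tau$. Hence,
\begin{align}\label{ineq:stopped}
\sum_{Q\in\mathcal Q}\mu(Q)\ge c\tau .
\end{align}
Let $n=\lceil(2/\beta)\log_2(1/\tau)\rceil$. Let $E$ be the union of the cubes $Q'\in\mathcal D_j(Q_0)$ with $j\ge n$ and $\rho_{Q'}\le1/2$. By \eqref{ineq:cube},
\begin{align*}
\mu(E)\le C\sum_{j\ge n}2^{-j\beta}P_\beta(F;Q_0)\le C\tau^2 .
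\end{align*}
For $\tau$ small, \eqref{ineq:stopped} therefore provides $Q\in\mathcal Q$ with $\mu(E\cap Q)\le\mu(Q)/2$. At least half of $\mu(Q)$ is then carried by cubes $Q'\in\mathcal D_n(Q)$ with $\rho_{Q'}>1/2$. Since $a\log a\ge-1$, the negative terms in $H_n(Q)$ sum to at least $-1$. With Lemma \ref{lem:entropy} for $\eps=\beta/10$, we obtain
\begin{align*}
\frac12\log\frac1{2\tau}-1\le H_n(Q)\le\frac15\log_2\frac1\tau+C .
\end{align*}
This is false for $\tau$ small, since $1/(5\log2)<1/2$.\qed\\

\noindent
\textit{Proof of Corollary \ref{cor:DGNM}.}
By \eqref{eq:J} and the symmetry of $J$, for all $\rho>0$ and all Borel sets $G$,
\begin{align*}
\int_{\bbr^d}\int_{\bbs^{d-1}}\int_{\rho\le|r|<2\rho}\bbone_G(x+r\theta)\,dr\,\sigma_x(d\theta)\,dx&\le\frac{(2\rho)^{1+\alpha}}{2-\alpha}\int_GJ\big(y,B(y,2\rho)\setminus B(y,\rho)\big)\,dy\\
&\le8\Lambda\rho|G| .
\end{align*}
Summing over $\rho=L/2,L/4,\dots$ gives \eqref{eq:inflow} with the constant $4\Lambda$. The lower bound in \eqref{eq:comparable} is then Theorem \ref{thm:all} with $p=2$.

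For the upper bound, let $x,y\in\Omega$ with $\rho\le\|x-y\|<2\rho$. Average the inequality $|f(x)-f(y)|^2\le2|f(x)-f(z)|^2+2|f(y)-f(z)|^2$ over $z\in\Omega\cap B(x,\rho)$, a set of measure at least $c\rho^d$. By symmetry and \eqref{eq:J}, these pairs $(x,y)$ contribute at most
\begin{align*}
C(2-\alpha)\rho^{-d-\alpha}\int_\Omega\int_{\Omega\cap B(x,3\rho)}|f(x)-f(z)|^2\,dz\,dx .
\end{align*}
The sum over dyadic $\rho$ is at most $C(2-\alpha)[f]^2_{\alpha/2,2,\Omega}$.

By \eqref{eq:comparable}, the form satisfies the Nash inequality of the fractional Laplacian, and the second point follows from \cite[Theorem 2.1]{CKS}. For the third point, we use the regularity theorem of Dyda and Kassmann \cite{DK}. It gives the H\"older estimate, uniformly in $\alpha\in[\alpha_0,2)$, under three hypotheses: the comparability \eqref{eq:comparable} on balls, the existence of cut-off functions at scale $\rho$ with carr\'e du champ at most $C\rho^{-\alpha}$, and a power decay of the tails of $J$. The last two follow from $\int\min(1,\|x-y\|^2/\rho^2)\,J(x,dy)\le C\rho^{-\alpha}$, which is a consequence of \eqref{eq:J}. The test functions in that proof are Lipschitz cut-offs times Lipschitz functions of $f$. They belong to $H^{\alpha/2}(\bbr^d)$, so \eqref{eq:weak} extends to them by density.\qed

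\section{Nikodym sets}\label{sec:nikodym}
\noindent
\textit{Proof of Theorem \ref{thm:nikodym}.}
Assume that $N$ is a Nikodym set of dimension less than $d-s$. We construct small perturbations of the unit ball, and fields, with arbitrarily small energy.\\
\textbf{Step 1:} By measurable selection, the direction of the line through $x$ can be chosen as a Borel function of $x$, off a null set. On a set of positive measure, it lies in a cap of radius $1/(4d)$. The rational translates of a set of positive measure cover almost all of $\bbr^d$. So there is a countable union $N_0$ of rotated and translated copies of $N$ with the following property: almost every $x$ lies on $d$ lines contained in $N_0$ up to length zero, with Borel directions satisfying $\|\theta_i(x)-e_i\|\le1/(4d)$. Set $\theta_i(x)=e_i$ at the remaining points. Then $\sigma^0_x=d^{-1}\sum_i\delta_{\theta_i(x)}$ is a $1/(2d)$-field, and $N_0$ has zero $(d-s)$-dimensional Hausdorff measure.

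Set $N_1=N_0+h$ and $\sigma^1_x=\sigma^0_{x-h}$. Since $|N_0|=0$, Fubini's theorem provides $h$ such that, for $i=0,1$ and almost every $x$, the lines through $x$ selected by $\sigma^i_x$ meet $N_{1-i}$ in length zero. Let $\tilde\sigma_x=\sigma^1_x$ for $x\in B_1$, and $\tilde\sigma_x=\sigma^0_x$ otherwise. Consider the images under $(x,r,\theta)\mapsto x+r\theta$ of the finite measure $e^{-\|x\|-|r|}dr\,\tilde\sigma_x(d\theta)\,dx$, restricted to $x\in B_1$ and to $x\notin B_1$. They are carried by $N_1\setminus N_0$ and by $N_0\setminus N_1$, respectively. By inner regularity, they are carried by increasing unions of compact sets $K_1^k\subset N_1\setminus N_0$ and $K_0^k\subset N_0\setminus N_1$.\\
\textbf{Step 2:} For a Borel set $F$, let
\begin{align*}
a_F(x)=\int_{\bbs^{d-1}}\int_{\bbr}|\bbone_F(x+r\theta)-\bbone_F(x)|\,\frac{dr}{|r|^{1+s}}\,\tilde\sigma_x(d\theta),
\end{align*}
and define $g_F(x)$ in the same way with $d^{-1}\sum_i\delta_{e_i}$ in place of $\tilde\sigma_x$. Choosing at each point the better of these two measures gives a $1/(2d)$-field. Our hypothesis thus implies that
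\begin{align}\label{ineq:min}
|F|^{\frac{d-s}d}\le C\int_{\bbr^d}\min(a_F,g_F)\,dx,
\end{align}
for all bounded open sets $F$ of finite perimeter. Note that $g_{F\cup F'}$ and $g_{F\setminus F'}$ are at most $g_F+g_{F'}$. Since $s<1$, we also have $\int g_B\,dx=cr^{d-s}$ for every ball $B$ of radius $r$.

Let $F^k=(B_1\cup K_1^k)\setminus K_0^k$. For almost every $x$, Step 1 shows that $\bbone_{F^k}(x+r\theta)-\bbone_{F^k}(x)$ tends to zero for $dr\,\tilde\sigma_x(d\theta)$-almost every $(r,\theta)$. It also shows that this difference is dominated by $|\bbone_{B_1}(x+r\theta)-\bbone_{B_1}(x)|$. Hence, $a_{F^k}\to0$ almost everywhere.\\
\textbf{Step 3:} Fix $k$. For $i=0,1$, cover $K_i^k$ by finitely many balls which meet it and whose radii satisfy $\sum r^{d-s}\le1/j$. Let $O_i^j$ be their union. The set $F^{k,j}=(B_1\cup O_1^j)\setminus\overline{O_0^j}$ is bounded, open and of finite perimeter, and $|F^{k,j}|\to|B_1|$ as $j\to+\infty$. The compact sets $K_0^k$ and $K_1^k$ are disjoint, so $\bbone_{F^{k,j}}\to\bbone_{F^k}$ everywhere. Near each point outside $K_0^k\cup K_1^k\cup\partial B_1$, these functions are constant on a fixed neighborhood for $j$ large. Thus, $a_{F^{k,j}}\to a_{F^k}$ almost everywhere. Finally, $g_{F^{k,j}}$ is bounded by $g_{B_1}$ plus a non-negative function of integral at most $2c/j$. By \eqref{ineq:min} and dominated convergence,
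\begin{align*}
|B_1|^{\frac{d-s}d}\le C\int_{\bbr^d}\min(a_{F^k},g_{B_1})\,dx .
\end{align*}
The right-hand side tends to zero as $k\to+\infty$, which is a contradiction.\qed

\begin{rem}
Step 1 only uses that $|N|=0$. With the sets of \cite{Falconer}, it shows that, for $d\ge2$, the function $\bbone_{B_1}$ can be modified on a null set so as to have zero energy for the field $\tilde\sigma$. Some pointwise assumption on $f$, such as lower semicontinuity, is therefore needed in Theorem \ref{thm:three}.
\end{rem}

\section{Appendix}
\noindent
\textit{Proof of Proposition \ref{prop:counter}.}
\textbf{Step 1:} We construct a periodic set $A_1\subset\bbr$ such that $\bbone_{A_1}dx$ and $\bbone_{\bbr\setminus A_1}dx$ are both doubling. Fix $\gamma\in(0,1-\alpha)$. Choose an integer $b\ge4$ with $q:=4b^{\gamma-1}<b^{-\alpha}$, and $\eps\in(0,1)$ with $(\eps b)^\gamma\le b^{\gamma-1}$. Define a $b$-adic martingale by $f_0=1/2$ and the following rule. If $f_n=a$ on a $b$-adic interval of length $b^{-n}$, then $f_{n+1}=a$ on its first and last children. On the $b-2$ other children, $f_{n+1}$ takes the values
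\begin{align*}
\eps a+(1-\eps)\xi_i,\qquad\xi_i=\min\big(1,((b-2)a-i+1)_+\big),\quad1\le i\le b-2 .
\end{align*}
The numbers $\xi_i$ have mean $a$, and all but at most one of them belong to $\{0,1\}$.

The ratios $f_{n+1}/f_n$ and $(1-f_{n+1})/(1-f_n)$ lie in $[\eps,b]$. Since the extreme children inherit their value, the values of $f_n$ on two adjacent intervals are either equal or those of two siblings of some generation. Hence, they differ by a factor at most $b/\eps$, and the same holds for $1-f_n$.

Let $m_n=\min(f_n,1-f_n)$. We have $m_{n+1}\le bm_n$ on every child, and $m_{n+1}\le\eps bm_n$ on the children with $\xi_i\in\{0,1\}$. For the last bound when $a\le1/2$, note that $\xi_i=1$ forces $a\ge1/b$; the case $a\ge1/2$ is symmetric. At most three children are not of this type, so $\int_0^1m_{n+1}^\gamma\le q\int_0^1m_n^\gamma$, and thus $\int_0^1m_n\le q^n$. Therefore, $f_n$ converges to the indicator of a set $A_1$, and
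\begin{align*}
\|\bbone_{A_1}-f_n\|_{L^1(0,1)}=2\int_0^1f_n(1-f_n)\le2q^n .
\end{align*}
Since $f_n$ is the density of $A_1$ in the $b$-adic intervals, the above bounds on ratios give both doubling properties. They also give $|f_n(\cdot+h)-f_n|\le(b/\eps)m_n$ for $|h|\le b^{-n}$. Hence, $\|\bbone_{A_1}(\cdot+h)-\bbone_{A_1}\|_{L^1(0,1)}\le Cq^n$ for these $h$.\\
\textbf{Step 2:} Let $A=A_1\times\bbr^{d-1}$. Since $\sum_nb^{n\alpha}q^n<+\infty$, the function $\bbone_A$ belongs to $H^{\alpha/2}_{\operatorname{loc}}(\bbr^d)$. Let $A_x$ be the one of the sets $A$ and $\bbr^d\setminus A$ which contains $x$, and set
\begin{align*}
k(x,y)=\frac{\bbone_{A_x}(y)}{\|x-y\|^\alpha\,\big|A_x\cap B\big(\tfrac{x+y}2,\|x-y\|\big)\big|} .
\end{align*}
This kernel is symmetric. If $\|z-x\|=2r$ and $y\in B(z,r)$, the denominator is comparable to $r^\alpha|A_x\cap B(z,r)|$ by the doubling property. This proves \eqref{eq:balls}.

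There are no jumps between $A$ and its complement, so $\bbone_A$ has zero energy and solves \eqref{eq:weak}. Both sets have positive measure in every ball. Hence, $\bbone_A$ has no continuous version, and the lower bound in \eqref{eq:comparable} fails on every ball. Finally, let $\zeta\in\mathcal C_c^\infty(B_2)$ be equal to one on $B_1$ and let $f=\bbone_A\,\zeta(\cdot/\rho)$, with $\rho$ large. The energy of $f$ on $\bbr^d$ is at most $C\rho^{d-\alpha}$, whereas $[f]^2_{\alpha/2,2,\bbr^d}\ge c\rho^d$ by periodicity. The proof of the upper bound in \eqref{eq:comparable} applies to $J$, so the energy is continuous on $H^{\alpha/2}(\bbr^d)$. By density, the lower bound fails on $\mathcal C_c^\infty(\bbr^d)$ as well.\qed

\end{document}
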